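\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sN}{\mathsf{N}}

\begin{document}
\title[The optimal Denjoy theorem in every genus]{The Optimal Denjoy Theorem in Every Genus,\\ for smooth Generalized Interval Exchange Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irrational Generalized Interval Exchange Transformation of genus $g\geqslant 2$ has at most $2g-3$ orbits of wandering intervals, provided that the logarithm of its derivative has bounded variation. There is no condition on the rotation number, on the number of branches or on the derivatives at the singularities. In genus one the same proof gives Denjoy's theorem. The bound is optimal: in every genus we construct an affine interval exchange transformation that attains it. No bound exists in class $\mathcal C^1$. The proof counts the discs in the complement of a graph made of long pieces of wandering leaves.
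\end{abstract}
\maketitle

\section{Introduction}

Denjoy \cite{Denjoy} proved that a circle diffeomorphism with irrational rotation number has no wandering interval if the logarithm of its derivative has bounded variation. Circle diffeomorphisms are the return maps of flows on the torus. On a surface of genus $g$, their role is played by generalized interval exchange transformations (GIET), which cut an interval into finitely many pieces and rearrange them by increasing homeomorphisms. When these are translations, or affine maps, one speaks of an IET, or of an AIET. Poincar\'e's part of the theory holds in every genus: an irrational GIET is semi-conjugate to a minimal IET \cite{Yoccoz05}. We refer to \cite{Yoccoz10,MMY12,GU} for background.

Denjoy's part fails when $g\geqslant 2$. The first affine counterexample is due to Levitt \cite{Levitt}. Examples with periodic combinatorics were studied by Camelier and Gutierrez \cite{CG}, Cobo \cite{Cobo}, Bressaud, Hubert and Maass \cite{BHM}, and Cobo, Guti\'errez-Romo and Maass \cite{CGM}. Marmi, Moussa and Yoccoz \cite{MMY10} found affine counterexamples over almost every IET, and Ghazouani and Ulcigrai \cite{GU} carried this to non-linear maps in their work on rigidity in genus two. By perturbing pseudo-Anosov maps, Carrand \cite{Carrand} obtained $\mathcal C^1$ examples with any number of orbits of wandering intervals.

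These works leave open what Denjoy's hypothesis does forbid in higher genus. For affine maps, the description of their deformations in \cite[Section 2.2]{MMY10} bounds the number of orbits of wandering intervals in terms of the number of branches. Such a bound does not distinguish the torus from other surfaces. We know of no earlier bound that contains Denjoy's theorem. In this paper we find the optimal one.

A \emph{wandering interval} of a GIET $T$ is an open interval on which all the iterates $T^n$, $n\in\mathbb Z$, are defined, and whose iterates are pairwise disjoint. The semi-conjugacy $h$ collapses it to a point. Wandering intervals $W_1,\dots,W_k$ are \emph{independent} if $h(T^nW_i)\neq h(T^mW_j)$ for all $n,m$ and all $i\neq j$. We denote by $w(T)$ the supremum of such $k$. When $h$ is injective over the orbits of the singularities, $w(T)$ is simply the number of orbits of intervals collapsed by $h$. We say that $T$ is of class $\mathcal C^{1+BV}$ if its branches are $\mathcal C^1$ diffeomorphisms and $\log DT$ has bounded variation. This class contains all $\mathcal C^2$ GIET.

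\begin{theorem}\label{thm:main}
Let $T$ be an irrational GIET of genus $g$ and of class $\mathcal C^{1+BV}$.
\begin{enumerate}[label=(\roman*)]
\item If $g=1$, then $T$ has no wandering interval.
\item If $g\geqslant 2$, then $w(T)\leqslant 2g-3$.
\end{enumerate}
\end{theorem}

The first item is Denjoy's theorem. The second says, for instance, that in genus two there is at most one orbit of wandering intervals, whatever the rotation number. It is also a topological obstruction to smoothing. Carrand asks in \cite{Carrand} whether his construction can be of class $\mathcal C^2$ when $g\geqslant2$. If it produces more than $2g-3$ orbits, then the resulting GIET is not even topologically conjugate to a $\mathcal C^2$ GIET with the same combinatorial data.

Theorem~\ref{thm:main} will follow, by Lemma~\ref{lem:reduction}, from a statement on Birkhoff sums which is of interest already when $T$ is an IET. We write $S_n\varphi=\sum_{0\leqslant j<n}\varphi\circ T^j$ for $n\geqslant0$ and $S_n\varphi=-\sum_{n\leqslant j<0}\varphi\circ T^j$ for $n<0$. A point is \emph{regular} if all its iterates are defined.

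\begin{theorem}\label{thm:sums}
Let $T$ be an irrational GIET of genus $g$ and let $\varphi$ be a function of bounded variation. Let $x_1,\dots,x_k$, with $k\geqslant1$, be regular points such that
\begin{enumerate}[label=(\roman*)]
\item $h(T^nx_i)\neq h(T^mx_j)$ for all $n,m$ and all $i\neq j$,
\item $S_n\varphi(x_i)\to-\infty$ as $n\to+\infty$ and as $n\to-\infty$, for every $i$.
\end{enumerate}
Then $k\leqslant 2g-3$.
\end{theorem}

The proof is topological. We draw long arcs of the $k$ leaves on the surface and attach their ends to nearby arcs. If $k>2g-2$, the complement of this graph contains a disc. Denjoy's distortion estimate shows that the Birkhoff sums nearly cancel around any embedded disc, and this contradicts (ii). Excluding $k=2g-2$ is more delicate, and uses the recurrence of the leaves in a second way. The count is similar in spirit to Novikov's inequalities for closed $1$-forms \cite{Novikov}. The result may be compared with Katok's theorem that there are at most $g$ ergodic invariant probability measures \cite{Katok}.

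The bound cannot be improved, even for affine maps.

\begin{theorem}\label{thm:example}
For every $g\geqslant2$ and every $1\leqslant r\leqslant 2g-3$, there is an irrational AIET $T$ of genus $g$, with $2g$ branches, such that $w(T)=r$.
\end{theorem}

This theorem will follow from Propositions~\ref{prop:lengths} and \ref{prop:summable}. We use an explicit induction with rapidly growing parameters, as Keane did to construct non-uniquely ergodic IET \cite{Keane77}. The passage from summable weights along an orbit to a wandering interval is the blow-up used in \cite{CG,Cobo,BHM,MMY10}.

\subsection{Organisation of the Paper}
Section~\ref{sec:suspension} fixes the setting, reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:sums}, and gives two facts about polygons in the suspension. In Section~\ref{sec:graphs} we define the graphs and classify the discs in their complements. Theorem~\ref{thm:sums} is proved in Section~\ref{sec:bound} by applying this classification three times. Section~\ref{sec:example} contains the affine examples. We end with two questions.

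\section{Suspension of a GIET and heights of paths}\label{sec:suspension}

In this section we recall the standard facts that we need. We then rewrite the bounded variation hypothesis as an estimate on the surface.

\subsection{Irrational GIET}
A GIET $T$ on a bounded open interval $I$ is given by two partitions of $I$, up to finitely many points, into open intervals $I^t_\alpha$ and $I^b_\alpha$, and by increasing homeomorphisms $T:I^t_\alpha\to I^b_\alpha$. The points separating the $I^t_\alpha$ are the \emph{singularities} of $T$, and $T$ is not defined there. A \emph{connection} is a finite orbit going from a singularity of $T^{-1}$ to a singularity of $T$. The combinatorial data are always assumed irreducible. An IET without connection is minimal \cite{Keane75}.

The map $T$ is \emph{irrational} if it has no connection and every letter wins infinitely often in the Rauzy--Veech algorithm. Every IET without connection is irrational. If $T$ is irrational, there are an IET $T_0$ without connection, with the same combinatorial data, and a continuous non-decreasing surjection $h$ such that $h\circ T=T_0\circ h$ on each branch. See \cite[Proposition 7]{Yoccoz05} and \cite[Section 2.4]{MMY12}.

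\begin{lemma}\label{lem:dense}
Let $x$ be a regular point of an irrational GIET. The points $h(T^nx)$, $n\in\mathbb Z$, are pairwise distinct. If $h$ is not constant on an open interval $K$, then the orbit of $x$ visits $K$ with bounded gaps, in both directions of time.
\end{lemma}

\begin{proof}
Let $y_n=h(T^nx)$. Then $y_{n+1}=T_0y_n$, unless $y_n$ is an endpoint of a branch of $T_0$. In that case $y_{n+1}$ or $y_{n+2}$ is a singularity of $T_0^{-1}$, by irreducibility, and from then on the sequence never meets an endpoint again. So $(y_n)$ follows $T_0$, except for at most two consecutive steps. A repetition would give a periodic orbit or a connection of $T_0$. The second claim follows from the minimality of $T_0$.
\end{proof}

\begin{lemma}\label{lem:reduction}
Theorem~\ref{thm:sums} implies Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
Let $W_1,\dots,W_k$ be independent wandering intervals, choose $x_i\in W_i$, and set $\varphi=\log DT$. The iterates of $W_i$ are disjoint, so the oscillation of $S_n\varphi=\log DT^n$ on $W_i$ is at most the variation of $\varphi$. Hence $DT^n(x_i)\leqslant e^{\operatorname{Var}\varphi}\,|T^nW_i|/|W_i|$, which tends to $0$ as $|n|\to\infty$.
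\end{proof}

\subsection{Polygons}
The zippered rectangles construction \cite{Veech,Yoccoz10} glues one rectangle over each $I^t_\alpha$, with its top attached to $I$ by $T$. It gives a closed oriented surface $X$ with an oriented foliation, whose singular points have index at most $0$. The interval $I$ is a transversal and $T$ is its first return map. The genus $g$ of $X$ is the \emph{genus} of $T$. It depends only on the combinatorial data, and $T$ has at least $2g$ branches. We picture $I$ as horizontal and the leaves as going up. The pull-back of Lebesgue measure by $h$ is a transverse measure invariant under holonomy.

Fix $\varphi$ of bounded variation, and let $V$ be the total variation of $\varphi$ extended by $0$ outside $I$. The \emph{height} of the leaf segment from $x$ to $T^nx$, $n\in\mathbb Z$, is $S_n\varphi(x)$. Segments of $I$ have height $0$, and heights add under concatenation. A \emph{polygon} is a connected open subset of $X$ bounded by finitely many segments of these two kinds. A segment may bound the polygon on both of its sides. By the boundary of a polygon we always mean the boundary of the compact surface obtained by cutting along these segments.

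The next lemma is Denjoy's distortion estimate. It is the only place in the proof of Theorem~\ref{thm:sums} where we need more than the boundedness of $\varphi$.

\begin{lemma}\label{lem:stokes}
The height of the oriented boundary of a polygon lies in $[-V,V]$.
\end{lemma}

\begin{proof}
Let $M$ be a copy of $I$ pushed slightly up along the leaves. The height of a path is the sum of the values of $\varphi$ at its crossings with $M$, counted with signs. The polygon meets $M$ in disjoint open intervals. Its boundary crosses $M$ upward at their right endpoints and downward at their left endpoints, except when these are endpoints of $M$. So the height is a sum of increments of the extension of $\varphi$ over disjoint intervals.
\end{proof}

A horizontal side of a polygon is a \emph{cusp} if both of its corners are convex, so that the boundary reverses its vertical direction there. It is a \emph{step} if one corner is convex and the other is reflex.

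\begin{lemma}\label{lem:index}
Let $D$ be a polygon which is a disc, and whose horizontal sides are all cusps or steps. Then $D$ has at least two cusps. If it has two cusps and no step, it is a flow box: the holonomy in $D$ is a homeomorphism from one cusp onto the other.
\end{lemma}

\begin{proof}
If there are $c$ cusps, the Poincar\'e--Hopf formula says that $1-c/2$ is the sum of the indices of the singular points in $D$. Hence $c\geqslant2$. If $c=2$, all these indices vanish, and the foliation is topologically non-singular in $D$. The last claim then follows from the Poincar\'e--Bendixson theorem.
\end{proof}

\section{Graphs made of leaves and their discs}\label{sec:graphs}

From now until the end of Section~\ref{sec:bound}, we fix $T$, $\varphi$ and $x_1,\dots,x_k$ as in Theorem~\ref{thm:sums}. We build graphs from arcs of their leaves, and show in Proposition~\ref{prop:discs} that only two kinds of discs can appear in the complement.

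\subsection{Systems of arcs}
By Lemma~\ref{lem:dense}, the points $h(T^nx_i)$ are pairwise distinct. Choose two points $u<v$ on the orbit of $x_1$, whose images by $h$ are interior points, and set $K=(u,v)$. Replace each $x_i$ by another point of its orbit, so that $h(x_i)$ is an interior point outside $[h(u),h(v)]$. We call the $x_i$ the \emph{base points}.

The \emph{depth} of $y=T^nx_i$ is
\[
\delta(y)=-S_n\varphi(x_i).
\]
Only finitely many points have depth less than a given number. The leaf segment from $y$ to $y'$ has height $\delta(y)-\delta(y')$. The \emph{type} of $T^nx_i$ is \emph{forward} if $n>0$ and \emph{backward} if $n<0$.

A \emph{system} is a choice of integers $m_i<0<n_i$ such that $T^{m_i}x_i$ and $T^{n_i}x_i$ lie in $K$, and such that $u$ and $v$ are of the form $T^nx_1$ with $m_1<n<n_1$. We use the following terms.
\begin{itemize}
\item The leaf segment from $T^{m_i}x_i$ to $T^{n_i}x_i$ is an \emph{arc}. The base point divides it into a backward and a forward \emph{half-arc}.
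\item The points $T^nx_i$ with $m_i\leqslant n\leqslant n_i$ are the \emph{strands}. Those with $n=m_i$ or $n=n_i$ are the \emph{ends}, and the others are \emph{inner} strands.
\item A \emph{cluster} is a maximal set of ends not separated in $I$ by an inner strand. It lies between two consecutive inner strands in $[u,v]$, its left and right \emph{walls}. It is \emph{mixed} if it contains ends of both types, and \emph{pure} otherwise.
\end{itemize}

Suppose that some of the clusters are \emph{marked}. The \emph{bar} of a marked cluster is the segment of $I$ between its two walls. The bar of an unmarked cluster is the segment from its leftmost end to its right wall. Let $\Gamma$ be the union of the arcs and the bars. The components of $X\smallsetminus\Gamma$ are polygons, which we call \emph{faces}.

Forward ends are attached to the lower side of their bar, and backward ends to the upper side. So the bar of a marked pure cluster has one side with no end attached. We call it a \emph{free side}.

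\begin{lemma}\label{lem:euler}
If $r$ clusters are marked, then at least $k+r-(2g-2)$ faces are discs.
\end{lemma}

\begin{proof}
The graph is obtained from $k$ disjoint arcs by adding $2k+r$ edges: one to the right of each end, and one more for each marked cluster. So $\chi(\Gamma)=-k-r$, and the Euler characteristics of the faces add up to $2-2g+k+r$. Only discs contribute positively, and each contributes $1$.
\end{proof}

\subsection{Walking inward}
Follow the boundary of a face along one side of a half-arc, in the direction of the base point. We call this \emph{walking inward}. The walk goes down along forward half-arcs and up along backward ones. It stays on the half-arc until it reaches either the base point, or a wall $w$ where a bar is attached on the side being followed.

In the second case the boundary runs along the side of the bar on which it has arrived. The ends attached to that side are those whose type is opposite to the type of $w$. So exactly one of the following happens.
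\begin{enumerate}[label=(\alph*)]
\item The cluster contains an end of the opposite type. The boundary reaches the first such end $e$ and leaves along its half-arc. This is a cusp. The walk passes from a left side to a right side, or conversely.
\item All the ends have the type of $w$, and the cluster is unmarked. Then $w$ is the right wall. The boundary goes round the leftmost end $e$ and leaves along the left side of its half-arc. This is a step, from a left side to a left side.
\item All the ends have the type of $w$, and the cluster is marked. The boundary runs along the free side, and we say that the walk \emph{stops}.
\end{enumerate}
In cases (a) and (b) the walk continues inward. We say that it \emph{turns} from $w$ to $e$, with \emph{gain} $\delta(e)-\delta(w)$. A face which is a disc is \emph{blocked} if some inward walk on its boundary stops. It is \emph{cyclic} if an inward walk goes all the way round its boundary without meeting a base point.

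A system is \emph{$C$-tolerant}, for $C\geqslant0$, if
\begin{enumerate}[label=(T\arabic*)]
\item $\delta(e)\geqslant\delta(w)-C$ for every end $e$ and each wall $w$ of its cluster,
\item on each side of each base point, the nearest strand exists, lies outside $[u,v]$, and has depth greater than $4kC+2V$.
\end{enumerate}

\begin{lemma}\label{lem:T2}
Given $C$, condition {\rm(T2)} holds for every system whose ends are deep enough.
\end{lemma}

\begin{proof}
The set of points of depth at most $4kC+2V$ is finite. By Lemma~\ref{lem:dense}, on each side of each base point we can fix a point of the orbit of $x_1$ which is closer to it than $u$, $v$ and all the other points of this set. These finitely many points are strands as soon as the ends are deep enough.
\end{proof}

\begin{proposition}\label{prop:discs}
In a $C$-tolerant system, every face which is a disc is blocked or cyclic. Moreover a cyclic disc has the following properties.
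\begin{enumerate}[label=(\roman*)]
\item It has at most $4k$ turns, and the sum of their gains lies in $[-V,V]$.
\item It has at least two cusps.
\item If exactly one cluster is marked, it has exactly two cusps. One of them is at the left wall of the marked cluster, and the walk makes no turn on its way from the other cusp to this one.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D$ be a disc. Before closing up, an inward walk enters each side of each half-arc at most once, so it makes at most $4k$ turns.

Fix an origin on a horizontal side of $D$. For a strand $y$ on the boundary of $D$, let $\Lambda(y)$ be the sum of $\delta(y)$ and of the height of the boundary path from the origin to $y$, in the positive direction. Then $\Lambda$ is constant along each vertical side. At a turn it changes by the gain. There is one exception: passing the origin causes an extra change, of size at most $V$ by Lemma~\ref{lem:stokes}.

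Walk inward from a vertical side on which $\Lambda$ takes its maximum $\Lambda_{\max}$, and suppose that the walk reaches a base point $x$. By (T1), $\Lambda(x)\geqslant\Lambda_{\max}-4kC-V$. Let $y$ be the strand nearest to $x$ on the side of $D$. By (T2), the segment of $I$ between $x$ and $y$ meets no bar, so it is a chord of $D$. Apply Lemma~\ref{lem:stokes} to the part of $D$ cut off by this chord away from the origin. Since $\delta(x)=0$, we get
\[
\Lambda(y)\geqslant\Lambda(x)+\delta(y)-V>\Lambda_{\max},
\]
which is absurd. So this walk stops or closes up, and $D$ is blocked or cyclic.

Now let $D$ be cyclic. The changes of depth around its boundary add up to zero, so the sum of the gains equals the height of the boundary, traversed in the direction of the walk. Hence (i) follows from Lemma~\ref{lem:stokes}, and (ii) follows from Lemma~\ref{lem:index}.

The walk can leave a right side only at the left wall of a marked cluster. With one marked cluster there is therefore at most one cusp from a right side to a left side. There are equally many cusps in the other direction. Together with (ii), this proves (iii).
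\end{proof}

\begin{remark}
If no cluster is marked, then no walk stops and a cyclic disc has no cusp. So a tolerant system has no disc at all, and Lemma~\ref{lem:euler} gives $k\leqslant2g-2$. Tolerant systems exist, as we show next. This already proves Denjoy's theorem. The rest of the work gains the last unit.
\end{remark}

\section{The bound $2g-3$}\label{sec:bound}

In this section we prove Theorem~\ref{thm:sums}. We assume that $k\geqslant2g-2$ and look for a contradiction. By Lemma~\ref{lem:euler}, there are always at least as many discs as marked clusters.

We first find a forward end and a backward end in the same cluster. We then shorten the arcs until a forward and a backward half-arc spiral towards each other, as on the two sides of a semi-stable closed leaf. Finally we extend one of them past the other.

We use a large parameter $\ell$. All the constants below are independent of $\ell$, and all the statements hold for $\ell$ large enough.

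\subsection{Balanced systems}
A system is \emph{$C$-balanced} if all its strands in $[u,v]$ have depth at most $\ell+C$, and all its ends have depth at least $\ell-C$. By Lemma~\ref{lem:T2}, such a system is $2C$-tolerant.

To get one, end each half-arc at its first point in $K$ of depth at least $\ell$. The return times to $K$ are bounded by Lemma~\ref{lem:dense}, and $\varphi$ is bounded. So the depths of these ends exceed $\ell$ by a bounded amount, and the system is $C_0$-balanced for some constant $C_0$.

\begin{lemma}\label{lem:cut}
Suppose that, in a $C$-balanced system, the boundary of a cyclic disc turns at a wall $w$. Let $C'=(8k+1)C+V$. Then $\delta(w)\geqslant\ell-C'$, and shortening the half-arc of $w$ so that it ends at $w$ gives a $C'$-balanced system.
\end{lemma}

\begin{proof}
Every gain is at least $-2C$. By Proposition~\ref{prop:discs}(i), the gain at $w$ is at most $V+8kC$, which gives the bound on $\delta(w)$. As $\ell$ is large, $w$ lies in $K$, and $u$ and $v$ remain inner strands after the shortening.
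\end{proof}

We call this operation \emph{cutting at $w$}. It makes $w$ an end, in the cluster of which it was a wall.

\begin{proposition}\label{prop:mixed}
For some constant $C$, there is a $C$-balanced system with a mixed cluster.
\end{proposition}

\begin{proof}
Start from the system above, and suppose that its $r$ clusters are all pure. Mark all of them. There are $r$ free sides and at least $r$ discs.

Take a regular point on the bar of a forward cluster, outside the orbits of the $x_i$. By Lemma~\ref{lem:dense}, its forward leaf meets the bar of a backward cluster. Consider the first such meeting, and the last meeting with a bar before it. Between them the leaf lies in a single face. It leaves the free side of a forward cluster and arrives at the free side of a backward cluster.

So two free sides belong to the same face, and at most $r-1$ discs are blocked. By Proposition~\ref{prop:discs}, there is a cyclic disc, and it has a cusp. At this cusp, a wall and an end of its cluster have opposite types. Cutting at this wall produces a mixed cluster.
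\end{proof}

\subsection{A flow box between two half-arcs}

\begin{proposition}\label{prop:box}
Up to reversing the orientation of the leaves, there are a constant $C_1$, a $C_1$-balanced system, and a cluster with walls $p<q$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The wall $p$ is forward, and its half-arc ends at the rightmost forward end $e$ of the cluster.
\item The wall $q$ is backward, and its half-arc ends at the leftmost backward end $f$ of the cluster.
\item The leaf segments from $p$ to $e$ and from $f$ to $q$ are the vertical sides of an open flow box $D$, disjoint from the arcs, with bottom $[p,f]$ and top $[e,q]$.
\item The depths of $p$ and $q$ are at least $\ell-C_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a balanced system with a mixed cluster $S$, and mark only $S$. There is a disc $D$. It is not blocked, because there is no free side. So it is cyclic, with two cusps as in Proposition~\ref{prop:discs}(iii). One cusp is at the left wall $p$ of $S$. The other leads to the end $e$ of the half-arc of $p$.

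If $e\notin S$, cut at $p$ and start again. Otherwise the second cusp is also at $S$, and it starts from the right wall $q$. Let $f$ be the end of the half-arc of $q$. If $f\notin S$, cut at $q$ and start again. Each cut keeps all the ends of $S$ and adds at least one. So there are at most $2k$ cuts, and by Lemma~\ref{lem:cut} the system stays balanced, with a constant independent of $\ell$.

In the end $e$ and $f$ both belong to $S$. The walk reaches $q$ along a half-arc that it has entered at $f$, by a turn at $S$. There is no step at a marked cluster, so this turn is the cusp at $p$. The whole walk is therefore $p\to f\to q\to e\to p$, with no step. By Lemma~\ref{lem:index}, $D$ is a flow box.

The walls $p$ and $q$ have opposite types, so we may assume that $p$ is forward. Items (i)--(iii) now follow from case (a) in the description of the walk, and (iv) follows from Lemma~\ref{lem:cut}.
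\end{proof}

Reversing the orientation of the leaves, or that of $I$, changes neither the depths nor the validity of Lemmas~\ref{lem:dense}, \ref{lem:stokes} and \ref{lem:index}. So Section~\ref{sec:graphs} applies after either reversal. Reversing both preserves the conclusion of Proposition~\ref{prop:box}, and exchanges $(p,e)$ with $(q,f)$.

\subsection{Crossing the flow box}
Let $\rho:[p,f]\to[e,q]$ be the holonomy in $D$. It preserves the transverse measure, so $h\circ\rho-h$ is the positive constant $h(e)-h(p)$. Let $N\geqslant0$ be the least integer such that $\rho^N(e)>f$. Then $f\in\rho^N((p,e))$, and we can set
\[
e^*=\rho^N(e),\qquad f^*=\rho^{-N}(f)\in(p,e).
\]
The point $e^*$ is on the forward orbit of $e$, and $f^*$ is on the backward orbit of $f$. The intervals $\rho^j((f^*,e))$, $0\leqslant j\leqslant N$, are disjoint. So if $N\geqslant1$, the leaves from $(f^*,e)$ to $(f,e^*)$ sweep out a polygon. By Lemma~\ref{lem:stokes}, or trivially if $N=0$,
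\[
\delta(e^*)+\delta(f^*)\leqslant\delta(e)+\delta(f)+V\leqslant2\ell+2C_1+V.
\]
Reversing both orientations if necessary, we assume that $\delta(f^*)\leqslant\ell+C_1+V$.

Let $q^*=\rho(f^*)$. It is a backward point, and $p<f^*<e<q^*\leqslant q$. Lemma~\ref{lem:stokes}, applied to the part of $D$ between the leaves of $p$ and $f^*$, gives
$\delta(q^*)\leqslant\delta(f^*)+\delta(e)-\delta(p)+V$. Thus
\[
\delta(f^*),\ \delta(q^*)\leqslant\ell+C_2,\qquad\text{where } C_2=3C_1+2V.
\]

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Set
\[
Z=(p,q^*),\qquad \mathcal G=D\cup(p,q),\qquad C_3=(2k+2)C_1+C_2+V+1.
\]
We define a new system. The forward half-arcs are unchanged. The half-arc of $f$ is first extended to $f^*$. This extension stays in $\mathcal G$ and meets $Z$ only at $f^*$. Then every backward half-arc is extended to the first point strictly beyond its present end which
\begin{enumerate}[label=(\Alph*)]
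\item lies in $Z$ and has depth at least $\ell$, or
\item lies in $K\smallsetminus\mathcal G$ and has depth at least $\ell+C_3$.
\end{enumerate}
Such a point exists by Lemma~\ref{lem:dense}. The points $p$, $f^*$, $q^*$ and $q$ are inner strands of the new system.

\emph{The new system is tolerant.} All its ends have depth at least $\ell-C_1$. They lie in $Z$ or in $K\smallsetminus\mathcal G$, because the forward ends in $(p,q)$ are at most $e$.

A cluster in $Z$ has its walls in $[p,q^*]$. Each of them is a strand of the old system, or one of $f^*$ and $q^*$, or a point where (A) failed. So its depth is at most $\ell+C_2$.

A segment of $I$ that starts outside $\mathcal G$ can enter $\mathcal G$ only through $p$, $q$ or a vertical side of $D$, hence through an inner strand. So a cluster outside $\mathcal G$ has its walls outside $\mathcal G$. Each of them is a strand of the old system or a point where (B) failed, and its depth is at most $\ell+C_3$.

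By Lemma~\ref{lem:T2}, the new system is $(C_1+C_3)$-tolerant.

\emph{It has a cyclic disc.} Every inner strand in $(p,q]$ is backward, since the old system had no inner strand in $(p,q)$. Mark only the cluster of $e$. Its walls lie in $[f^*,q^*]$, so both are backward, while $e$ is forward. Hence no walk stops. By Lemma~\ref{lem:euler} and Proposition~\ref{prop:discs}, there is a cyclic disc with exactly two cusps.

\emph{The gains are too large.} One cusp goes from the left wall of the marked cluster to a forward end. Its gain is at least $-C_1-C_2$. It is followed by at most $k$ steps between forward half-arcs, each with gain at least $-2C_1$.

Then comes the other cusp, from a forward right wall to a backward end. The clusters in $Z$ have backward right walls, so this end is not in $Z$. It therefore satisfies (B), and the gain is at least $C_3-C_1$. There is no other turn. The sum of the gains is at least
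\[
C_3-(2k+2)C_1-C_2>V,
\]
which contradicts Proposition~\ref{prop:discs}(i).
\end{proof}

\section{Explicit affine maps attaining the bound}\label{sec:example}

In this section $k$ is an odd positive integer, and indices are taken modulo $k$. We construct an IET with $k+3$ branches, and a piecewise constant function whose Birkhoff sums tend quickly to $-\infty$ along $k$ orbits. Blowing up these orbits gives Theorem~\ref{thm:example}.

\subsection{A family of IET stable under induction}
Let $\lambda=(a,b,d,c_1,\dots,c_k)$ be a positive vector, and set $c=c_1+\dots+c_k$ and $m=c+d$. Consider intervals $\sA,\sB,\sD,\sC_i,\sN$ of lengths $a,b,d,c_i,c$. Let $F=F_\lambda$ be the IET on $(0,a+m+c+b)$ with top and bottom orders
\[
\begin{pmatrix}
\sA&\sN&\sD&\sC_1&\sC_2&\cdots&\sC_k&\sB\\
\sD&\sC_1&\sC_k&\cdots&\sC_2&\sA&\sB&\sN
\end{pmatrix}.
\]
The intervals $\sD$ and $\sC_1$ together form one branch. So $F$ has $k+3$ branches, and it is discontinuous at each of its $k+2$ singularities.

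We have $F(x)=x+m$ on $\sA$ and $F(x)=x-c$ on $\sB$. When $a>m$ and $b>c$, an orbit arrives in a $\sC_i$ after a run in $\sB$, and leaves it for a run in $\sA$.

Given integers $P,Q\geqslant1$ and a positive vector $\lambda'$, define $\lambda$ by
\begin{equation}\label{eq:rec}
\begin{aligned}
c_2&=a'+m'+c_1', &\qquad c_{i+1}&=c_i'\quad(2\leqslant i\leqslant k), &\qquad d&=b',\\
a&=Pm+b'+c', & b&=Qc+c_1+m'+c_1'. &&
\end{aligned}
\end{equation}
Then $a>m$ and $b>c$, and $m$ is the length of the domain of $F'=F_{\lambda'}$. We identify this domain with $(0,m)$ by the reflection $y\mapsto m-y$. With this identification, $\sB'=F\sD$ and $\sC_i'=F\sC_{i+1}$ for $2\leqslant i\leqslant k$, while $F\sC_2$ consists of $\sC_1',\sD',\sN',\sA'$ from left to right.

\begin{lemma}\label{lem:induction}
The map $F'$ is the first return map of $F^{-1}$ to $(0,m)$, and each of the intervals $\sA',\sB',\sD',\sC'_i,\sN'$ returns in one piece. Read in the direction of time of $F$, a step of $F'$ has itinerary
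\[
\sA^*\,\sD\quad\text{if it starts in }\sB',\qquad\qquad
\sA^*\,\sN\,\sB^*\,\sC_j\quad\text{if it starts in }F\sC_j .
\]
Here $\sA^*$ is a run of length $P$ or $P+1$, and $\sB^*$ is a run of length between $Q$ and $Q+2$.
\end{lemma}

\begin{proof}
Let $G$ be this return map, in the coordinate of $F$. The map $F^{-1}$ sends $y\in F\sD=(0,d)$ to $y+a+c$, and then subtracts $m$ until it reaches $(0,m)$. Since $a\equiv d+c'$ modulo $m$, we get $G(y)=y+c'$.

If $y\in F\sC_j$, write $F^{-1}y=a+m+z$ with $0<z<c$. Then $F^{-1}$ adds $c$ until it reaches $F\sN$, goes to the point $a+((z-b)\bmod c)$ of $\sN$, and subtracts $m$ until it reaches $(0,m)$. Hence
\[
G(y)\equiv c'+d+((z-b)\bmod c)\pmod m .
\]
We have $b\equiv c_1+c_2-a'$ modulo $c$, so $z\equiv b$ is the point which separates $\sN'$ from $\sA'$. The images are therefore laid down, starting from $c'+d$, in the order $\sA',\sC_2',\dots,\sC_k',\sC_1',\sD',\sN'$. Their total length is $m-d$, so exactly the last one, of length $c'$, passes $m$ and lands on $(0,c')$.

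From left to right, the images in $(0,m)$ are thus $\sN',\sB',\sA',\sC_2',\dots,\sC_k',\sC_1',\sD'$. After reflection this is the bottom order of $F'$. Inside an $F\sC_j$ the itinerary changes only at the two endpoints of $\sN'$. The lengths of the runs follow from $P<a/m<P+1$ and $Q<b/c<Q+2$.
\end{proof}

\begin{proposition}\label{prop:lengths}
For any positive integers $(P_n,Q_n)_{n\geqslant0}$, there are positive vectors $\lambda_n$ such that $(\lambda_n,\lambda_{n+1})$ satisfies \eqref{eq:rec} with $(P_n,Q_n)$ for all $n$. The IET $F_n=F_{\lambda_n}$ have no connection.
\end{proposition}

\begin{proof}
Start from any positive vector at level $n$, go down to level $0$ by \eqref{eq:rec}, and normalize the domain of $F_0$ to have length $1$. The domains at the other levels are shorter. A diagonal limit as $n\to\infty$ gives non-negative vectors $\lambda_n$ satisfying \eqref{eq:rec}, and none of them is zero.

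Suppose that $c_2=0$ at some level, and denote the next two levels by primes. Then $a'=m'=0$. In particular $c_2'=0$, so $m''=0$, and then $b'=0$. This gives $\lambda'=0$, a contradiction. So $c_2>0$ at every level. Each $c_i$ equals a $c_2$ of the same or a later level, so it is positive. By \eqref{eq:rec}, so are $a$, $b$ and $d$.

Now let $F=F_n$, and let $\widehat F$ be its first return map to $(0,m)$. Note that $m$ is a singularity of $F^{-1}$. So the forward orbit of a discontinuity of $\widehat F$ ends at a singularity of $F$ before returning. Different discontinuities give different singularities, and there are $k+2$ of each by Lemma~\ref{lem:induction}. Hence the backward orbit of every singularity of $F$ meets $(0,m)$, and does so first at a singularity of $\widehat F$. In the same way, the forward orbit of every singularity of $F^{-1}$ first meets $(0,m)$ at a singularity of $\widehat F^{-1}$.

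A connection of $F$ therefore meets $(0,m)$ along a connection of $\widehat F$, which gives a connection of $F_{n+1}$. The new connection has fewer points, since the singularities of $F$ lie outside $(0,m)$. This cannot go on for ever, so there is no connection.
\end{proof}

\subsection{Choice of the parameters}
Let $\omega$ be the function on the domain of $F_0$ equal to $-1$ on $\sA$, to $1$ on $\sB$, and to $0$ elsewhere.

\begin{proposition}\label{prop:summable}
For a suitable choice of $(P_n,Q_n)$, the IET $F_0$ has $k$ regular points $x_1,\dots,x_k$, on distinct orbits, such that $\sum_{t\in\mathbb Z}e^{S_t\omega(x_i)}<\infty$ for every $i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:induction}, a step of $F_n$, from $x$ to $F_nx=F_0^tx$, is a segment of $F_0$-orbit. It is run forward if $n$ is even and backward if $n$ is odd. Its height is $S_t\omega(x)$. There is a bound $M_n$ for $|t|$ which depends only on the $P_j$ and $Q_j$ with $j<n$. We will choose $P_n$ and $Q_n$ in terms of $n$ and $M_n$ only, so that at every level
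\begin{equation}\label{eq:signs}
\text{steps from $\sA$ have height $\leqslant-1$, and steps from $\sB$ have height $\geqslant1$.}
\end{equation}
This holds at level $0$. If it holds at level $n$, then by Lemma~\ref{lem:induction} it holds at level $n+1$ provided that
\begin{equation}\label{eq:PQ}
P_n\geqslant M_n+1,\qquad Q_n\geqslant M_n(P_n+3)+1.
\end{equation}

\emph{The points.} The interval $\sC_{j-1}$ of level $n+1$ is contained in $F_n\sC_j$, and its step begins by running backward through a step from $\sC_j$. By induction, every step of $F_n$ from $\sC_{i-n}$ contains a distinguished point in the interval $\sC_i$ of level $0$. We call this point its \emph{centre}. These centres fill an open interval $J_i^n$, and $J_i^{n+1}\subset J_i^n$.

When $i-n\equiv2$, the interval $J_i^{n+1}$ is a proper part of $J_i^n$, at its left end for the orientation of level $n$. This orientation changes at each level and $k$ is odd. So $J_i^n$ is shortened on each side infinitely often, and there is a point $x_i\in\bigcap_nJ_i^n$.

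The step of $F_n$ centred at $x_i$ meets no singularity in its interior, since the intervals return in one piece. As $n$ increases, it is extended alternately in the past and in the future. So these steps exhaust the orbit of $x_i$, and $x_i$ is regular. For $i\neq j$, the steps centred at $x_i$ and $x_j$ are different steps of $F_n$, so they have no interior point in common. Hence $x_i$ and $x_j$ lie on distinct orbits.

\emph{The sums.} A \emph{path of level $n$} is a segment of $F_n$-orbit with itinerary $\sB^s\sC_j\sA^{s'}$, where $s,s'\geqslant0$. If $x$ is the centre of its middle step, its \emph{weight} is the sum of $e^{S_t\omega(x)}$ over the points $F_0^tx$ of the underlying segment of $F_0$-orbit. Let $\Theta_n$ be the supremum of the weights. It is finite by \eqref{eq:signs}.

By Lemma~\ref{lem:induction}, a path of level $n+1$, read in the direction of time of $F_n$, has itinerary
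\[
(\sA^*\sN\sB^*\sC_2)^{s'}\;\sA^*\sN\;\sB^*\sC_j\;(\sA^*\sD)^{s}.
\]
The middle part $\sB^*\sC_j\sA^*$, or $\sB^*\sC_j$ if $s=0$, is a path of level $n$ with the same centre. We bound the weight of the two remaining parts, measuring heights from the centre.

The part on the right starts at height at most $M_n-P_n$. It consists of blocks $\sD\sA^*$, the last one being incomplete. By \eqref{eq:signs} and \eqref{eq:PQ}, each complete block lowers the height by at least $1$. The weight of a block is at most $C(M_n)$ times the exponential of its initial height. So this part has weight at most $C'(M_n)e^{-P_n}$.

The part on the left, read backward, starts at height at most $M_n-Q_n$. It consists of blocks $\sN\sA^*\sC_2\sB^*$, the last one being incomplete. Each complete block lowers the height by at least $1$. The weight of a block is at most $C(M_n,P_n)$ times the exponential of its initial height. So this part has weight at most $C'(M_n,P_n)e^{-Q_n}$.

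Choosing $P_n$ large, and then $Q_n$ large, we obtain \eqref{eq:PQ} and $\Theta_{n+1}\leqslant\Theta_n+2^{-n}$. The step of $F_n$ centred at $x_i$ is a path of level $n$. Hence $\sum_te^{S_t\omega(x_i)}\leqslant\Theta_0+2$.
\end{proof}

\subsection{Blowing up the orbits}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Apply Proposition~\ref{prop:summable} with $k=2g-3$. The map $F_0$ has $2g$ branches, so its genus is at most $g$. By Theorem~\ref{thm:sums}, applied to $F_0$ and $\omega$, its genus is at least $g$.

Let $\mu$ be the finite measure that gives mass $e^{S_t\omega(x_i)}$ to the point $F_0^tx_i$, for $t\in\mathbb Z$ and $1\leqslant i\leqslant r$. It has full support by minimality. For a set $E$ contained in one branch, $\mu(F_0E)=e^{\omega}\mu(E)$. Let $T$ be the AIET with the combinatorial data of $F_0$ whose top and bottom intervals have as lengths the $\mu$-measures of those of $F_0$. Let $h$ be the continuous non-decreasing map that sends the interval $[\mu((0,y)),\mu((0,y])]$ to $y$.

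Then $h\circ T=F_0\circ h$, and the non-trivial fibres of $h$ are exactly those over the $r$ chosen orbits. In particular $h$ is injective over the orbits of the singularities. So $T$ has no connection and has the same Rauzy--Veech path as $F_0$, which makes it irrational. The interiors of the non-trivial fibres are wandering intervals, and they form $r$ orbits. Hence $w(T)=r$.
\end{proof}

\section{Two questions}

\subsection{What about the other ergodic components?}
A $\mathcal C^2$ circle diffeomorphism with irrational rotation number is ergodic with respect to Lebesgue measure \cite{Herman}. For a GIET, Theorem~\ref{thm:main} controls the part of Lebesgue measure carried by the wandering intervals. It says nothing about the rest. What is the largest possible number of ergodic invariant sets of positive measure in their complement, for a $\mathcal C^2$ GIET of genus $g$? For an IET the answer is $g$ (the upper bound is in \cite{Katok}; see also \cite{Yoccoz10}).

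\subsection{What about dissipative saddles?}
The return map of a smooth flow with a dissipative hyperbolic saddle behaves like $|x|^\nu$, with $\nu\neq1$, near a singularity. Then $\log DT$ is unbounded and Lemma~\ref{lem:stokes} no longer applies. We do not know whether $w(T)$ is still bounded in terms of the genus for such maps.

\end{document}
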